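\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Weighted Gaussian invariant measures for BO]
{A necessary and sufficient condition for weighted Gaussian invariant measures of the Benjamin-Ono equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which translation invariant Gaussian measures can be multiplied by a density so as to become invariant under the Benjamin-Ono flow on the torus. Let $\sigma_n^2$ be the variance of the $n$-th Fourier coefficient. If
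$\sum_{m>n}\sigma_{m-n}^2(m-n)^{-2}(\sigma_m/\sigma_n-\sigma_n/\sigma_m)^2$
converges, the Gaussian measure is equivalent to an invariant probability measure. If it diverges, the Gaussian measure is singular with respect to all of them. This holds under a weak monotonicity assumption, which covers every nonincreasing sequence $(\sigma_n)$ in the well-posedness range $H^s$, $s>-1/2$. For Gevrey data, $\sigma_n=\exp(-n^\gamma)$, the transition occurs exactly at $\gamma=1/2$.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about invariant measures of the periodic Benjamin-Ono equation which have a density with respect to a Gaussian measure. Tzvetkov and Visciglia \cite{TV0,TV1} obtained a sequence of such measures from the conservation laws. In their construction the Gaussian measure is dictated by the quadratic part of a conservation law. Here we start from the Gaussian measure, and we decide whether or not an invariant density exists.

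We write the equation on $\R/2\pi\Z$ as
\begin{equation}\label{bo}
\partial_tu=H\partial_x^2u-\partial_x(u^2),
\end{equation}
where $H$ is the Hilbert transform. The normalization of \cite{TV1} is obtained by passing to $-2u(-t)$, which affects none of our statements. Let $H^s_0$ be the Sobolev space of real distributions with zero mean. G\'erard, Kappeler and Topalov \cite{GKT} proved that \eqref{bo} has a global continuous flow $\Phi_t$ on $H_0^s$ for $s>-1/2$, and that this range is sharp.

Given positive numbers $\sigma=(\sigma_n)_{n\geq1}$, let $\mu_\sigma$ be the law of
\begin{equation}\label{series}
\sum_{n\geq1}\sigma_n\big({\mathbf g}_ne^{inx}+\overline{{\mathbf g}_n}e^{-inx}\big),
\end{equation}
where the ${\mathbf g}_n$ are independent standard complex Gaussians, $\E|{\mathbf g}_n|^2=1$. Every nondegenerate centered translation invariant Gaussian measure on $H^s_0$ is of this form. The following is known.

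\begin{thm}[\cite{TV1,TV2,DTV,Deng}]\label{old}
Let $k\geq1$ be an integer and $\sigma_n=n^{-k/2}$. The weighted measures $F_{k/2,R}\,d\mu_\sigma$, $R>0$, built in \cite{Tz1,TV0} from the conservation laws, are invariant under the Benjamin-Ono flow.
\end{thm}

The case of even $k\geq6$ is the main theorem of \cite{TV1}. It was extended to $k\geq4$ in \cite{TV2} and to $k=2,3$ in \cite{DTV}, while $k=1$ is due to Deng \cite{Deng}. Other invariant measures were found later. Sy \cite{Sy} obtained one on $C^\infty$ as an inviscid limit. Tzvetkov \cite{Tz3} obtained many on each $H_0^s$, $s>-1/2$, from the Birkhoff coordinates of \cite{GK,GKT}. Neither paper shows that its measures have a density with respect to a Gaussian measure on the phase space.

We shall assume that, for some $\eps\in(0,1/2)$ and $C>0$,
\begin{equation}\label{H}
\sigma_m\leq Cm^{-\eps}\sqrt{\sigma_n}\qquad\text{for all } m\geq n\geq1 .
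\end{equation}
Taking $n=1$, this implies
\begin{equation}\label{A}
\sigma_m\leq Cm^{-\eps},
\end{equation}
so that $\mu_\sigma$ is carried by $H_0^s$ for some $s>-1/2$. Conversely, \eqref{H} holds for {\it every} nonincreasing sequence such that $\mu_\sigma(H_0^s)=1$ for some $s\in(-1/2,0]$, because then $m^{1+2s}\sigma_m^2$ is bounded. It also allows large oscillations: it holds whenever $n^{-s'}\lesssim\sigma_n\lesssim n^{-s}$ with $0<s\leq s'<2s$. Set
\begin{equation}\label{D}
\cD(\sigma)=\sum_{m>n\geq1}\frac{\sigma_{m-n}^2}{(m-n)^2}\Big(\frac{\sigma_m}{\sigma_n}-\frac{\sigma_n}{\sigma_m}\Big)^2 .
\end{equation}
Our main result is the following dichotomy.

\begin{thm}\label{main}
Assume \eqref{H}.
\begin{itemize}
\item[(i)] If $\cD(\sigma)<\infty$, there is $F_\sigma\in L^1(d\mu_\sigma)$, positive almost everywhere, such that $d\rho_\sigma=F_\sigma\,d\mu_\sigma$ is a probability measure invariant under $\Phi_t$ for all $t\in\R$.
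\item[(ii)] If $\cD(\sigma)=\infty$, then $\mu_\sigma$ is singular with respect to every Borel probability measure on $H_0^s$, $s>-1/2$, which is invariant under the flow.
\end{itemize}
For part (ii) it suffices to assume \eqref{A}.
\end{thm}

The origin of \eqref{D} is as follows. At high frequencies, the nonlinearity acts through Tao's gauge \cite{Tao}, that is, through multiplication by $\exp(\pm i\partial_x^{-1}u)$. To first order this couples the modes $n$ and $m$ with a coefficient of size $\sigma_{m-n}/|m-n|$. If the multiplier were independent of the function it acts on, $\cD(\sigma)<\infty$ would be the Feldman-H\'ajek condition. The theorem says that this linear prediction is exact for the nonlinear flow with large data.

We now describe the proof. The polynomial conservation laws do not help for a general $\sigma$. We use instead the compact group of rotations of the Birkhoff coordinates, and $\rho_\sigma$ is the average of $\mu_\sigma$ over this group.

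For (i) we show that each rotation preserves the null sets of $\mu_\sigma$. Its generator has the form $u\mapsto iA(u)u$, where $A(u)$ is Hermitian and dominated by a convolution in a Banach algebra adapted to $\sigma$. Such vector fields are anticipating analogues of the tangent processes of \cite{CC}. As in Cruzeiro's work \cite{Cr}, what is needed is exponential integrability of the Gaussian divergence. We prove a local version of it by a variant of Pisier's rotation argument \cite{Pi}, and conclude with the differential inequality of \cite{Tz2}.

For (ii) no estimate of the nonlinear maps in $\sigma$-weighted spaces is available. We use a single one-parameter subgroup, which is an explicit B\"acklund transformation, and we integrate by parts both before and after applying it. The trace term in the variance of a Gaussian divergence does not depend on the covariance, so estimates without the weight $\sigma$ suffice. Lower bounds then come from the Carbery-Wright inequality \cite{CW}. For other equations, a transition between quasi-invariance and singularity was found in \cite{CT} (cubic Szeg\H o), and invariant Gaussian measures are classified in \cite{Liu} (2D Euler).

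Here are some examples.

\begin{cor}\label{ex}
Case (i) of Theorem~\ref{main} occurs
\begin{itemize}
\item[(a)] for $\sigma_n=n^{-s}$, for every real $s>0$;
\item[(b)] for $\sigma_n=\exp(-an^\gamma)$, where $a,\gamma>0$, if and only if $\gamma<1/2$;
\item[(c)] for $\sigma_n=n^{-s}(2+\sin n^\gamma)$, where $s>1/2$ and $0<\gamma<1$, if and only if $\gamma<1/2$.
\end{itemize}
In (b) and (c), case (ii) occurs when $\gamma\geq1/2$.
\end{cor}

Example (a) contains the Gaussian measures of Theorem~\ref{old}. By (b), that scale of measures continues beyond $C^\infty$ and stops at the Gevrey class of order two. By (c), the answer is not determined by the regularity of the samples. Theorem~\ref{main} also has the following dynamical consequences.

\begin{cor}\label{dyn}
Assume \eqref{H} and $\cD(\sigma)<\infty$. Then $(\Phi_t)_*\mu_\sigma$ is equivalent to $\mu_\sigma$ for every $t$. The finite invariant measures which are absolutely continuous with respect to $\mu_\sigma$ are exactly the products of $\rho_\sigma$ by nonnegative integrable functions of the Birkhoff actions. If $E$ is any separable Banach space of distributions with $\mu_\sigma(E)=1$, then $\liminf_{n\to\infty}\|\Phi_n(u)-u\|_E=0$ for $\mu_\sigma$ almost every $u$.
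\end{cor}

In Sobolev norms, recurrence holds for all data by \cite{GK,GKT}. In Corollary~\ref{dyn} the norm may be, for instance, a Gevrey norm with no loss of radius.

Two questions are not settled here. Assumption \eqref{H} is used once, in Lemma~\ref{algebra}, and we do not know whether \eqref{A} suffices in (i). Also, (ii) is a statement about invariant measures; we do not prove that $(\Phi_t)_*\mu_\sigma\perp\mu_\sigma$ at a given time.

Part (i) is proved in Sections~\ref{s2} and~\ref{s3}, part (ii) in Sections~\ref{s4} and~\ref{s5}, and the corollaries in Section~\ref{s6}.

\begin{notation}
We set $e_n=e^{inx}$, $D=-i\partial_x$, $\la f,g\ra=\frac1{2\pi}\int f\bar g$ and $\la n\ra=\max(1,|n|)$. A distribution $f$ is identified with the sequence $\hat f$ of its Fourier coefficients, so $H^s$ and $\ell^r$ are spaces of sequences and of distributions. For potentials we write $u_n=\hat u(n)$ and $u^\sharp(n)=|u_n|+|u_{-n}|$. The projectors on $n\geq0$, $n\geq1$ and $|n|\leq N$ are $\Pi$, $\Pi_+$ and $\pi_N$, and $T_f=\Pi f\Pi$. For $l\neq0$, $\partial_l$ is the complex derivative with respect to $u_l$, so that $\partial_l\bar F=\overline{\partial_{-l}F}$. Finally $\mu=\mu_\sigma$, $\sigma_{-n}=\sigma_n$, $\sigma_0=1$, and
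\[
p_k=\frac{\sigma_k^2}{\la k\ra^2},\qquad w(m,n)=\max\Big(\frac{\sigma_m}{\sigma_n},\frac{\sigma_n}{\sigma_m}\Big)-1,\qquad \psi(k)=\sum_{n\geq1}w(n,n+|k|)^2 .
\]
Thus $\cD(\sigma)<\infty$ if and only if $\sum_kp_k\psi(k)<\infty$.
\end{notation}

\section{On the structure of the isospectral flows}\label{s2}
The aim of this section is Proposition~\ref{structure}. We first recall the results of \cite{GK,GKT} that we use. Let $0\leq\alpha<1/2$ and $u\in H_0^{-\alpha}$.
\begin{itemize}
\item[(F1)] The Lax operator $L_u=D-T_u$ is self-adjoint on $\Pi L^2$, with domain in $H^{1-\alpha}$. It has an orthonormal basis of eigenfunctions $(f_n)_{n\geq0}$, with eigenvalues $\lambda_n=n-\sum_{k>n}\gamma_k$, where $\gamma_k\geq0$. Moreover $\la f_0,1\ra\neq0$.
\item[(F2)] There is a homeomorphism $u\mapsto(\zeta_n)_{n\geq1}$ from $H_0^{-\alpha}$ onto the space of sequences with $\sum n^{1-2\alpha}|\zeta_n|^2<\infty$. It does not depend on $\alpha$, it preserves bounded sets in both directions, and $|\zeta_n|^2=\gamma_n$. The flow $\Phi_t$ multiplies $\zeta_n$ by $e^{it\omega_n}$, where $\omega_n=n^2-2\sum_k\min(n,k)\gamma_k$.
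\item[(F3)] On $H^0_0$ the $\zeta_k$ are analytic, and the derivative of $\zeta_k$ along the Hamiltonian vector field $\partial_x\nabla\gamma_n$ is $i\delta_{kn}\zeta_k$.
\end{itemize}
For a real sequence $\theta$, let $S_\theta$ be the map which multiplies each $\zeta_n$ by $e^{i\theta_n}$. This is a continuous action of the compact group $(\R/2\pi\Z)^\N$ on $H_0^{-\alpha}$, and $\Phi_t(u)=S_{t\omega(u)}u$.

Let $\Psi$ be an even weight on $\Z$, and let $\cB$ be the space with norm $\|a\|_\cB^2=\sum\Psi(k)|a(k)|^2$. We call $\cB$ {\it admissible} if $\cB\subset H^{1-\alpha}$ for some $\alpha\in[0,1/2)$, if $\Psi(k)^{1/k}\to1$ as $k\to\infty$, and if
\begin{equation}\label{adm}
\|a*b\|_\cB+\big\|\la\cdot\ra^{-1}\big((\la\cdot\ra a)*b\big)\big\|_\cB\leq C\|a\|_\cB\|b\|_\cB .
\end{equation}
We then let $W$ be the space of real zero mean $u$ with $\|u\|_W=\|(u_n/\la n\ra)\|_\cB<\infty$, and $W_\C$ its complexification. Recall that $H^\beta\cdot H^s\subset H^s$ for $\beta>1/2$ and $|s|\leq\beta$. Hence $\cB=H^{1-\alpha}$ is admissible, with $W=H_0^{-\alpha}$.

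In an admissible algebra finite sequences are dense and the weight is subexponential. So every character is the evaluation at a point of the circle, and the spectral radius formula gives
\begin{equation}\label{radius}
\lim_{j\to\infty}\|a^{*j}\|_\cB^{1/j}\leq\|a\|_{\ell^1}.
\end{equation}

\begin{prop}\label{structure}
Let $\cB$ be admissible and let $\theta$ be a bounded real sequence. Then $S_{t\theta}$ maps $W$ to itself, and it is the flow on $W$ of a locally Lipschitz vector field $X$ of the form
\[
X_j(u)=i\sum_{k\geq1}A_{jk}(u)u_k,\qquad j\geq1,
\]
with $A(u)$ Hermitian. Every point of $W$ is the center of a ball of $W_\C$ on which all the $A_{jk}$ are holomorphic and satisfy
\begin{equation}\label{Abound}
|A_{jk}|\leq a(j-k),\qquad|\partial_lA_{jk}|\leq\sum_{q\in\Z}\frac{a(j-k-q)\,a(q-l)}{\la q\ra}.
\end{equation}
Here $a\geq0$ is an even sequence depending on $u$, and $\|a\|_\cB$ is bounded on the ball.
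\end{prop}

For a sequence $(z_n)_{n\geq0}$ we set $[z]=\sup|z_n|+\sum|z_n-z_{n-1}|$. This norm is submultiplicative. For $\xi,\eta\in\Z$ we put
\[
g_n(\xi)=\hat f_n(n+\xi),\qquad\Gamma_n(\xi,\eta)=g_n(\xi)\overline{g_n(\eta)} .
\]
We write $[g](\xi)$ and $[\Gamma](\xi,\eta)$ for their norms as sequences in $n$. We need two lemmas.

\begin{lem}\label{majorant}
Let $u\in W$. The phases of the $f_n$ can be chosen so that $[g]\leq b$, where $b\in\cB$ is even and $\|b\|_{\ell^1}$ is bounded in terms of $\|u\|_{H^{-\alpha}}$.
\end{lem}

\begin{proof}
The eigenvalue equation reads
\[
(\xi+n-\lambda_n)\,g_n(\xi)={\bf 1}_{n+\xi\geq0}\,(u*g_n)(\xi).
\]
The sequence $n-\lambda_n$ decreases from $|\lambda_0|$ to $0$. So for $|\xi|>K\geq2|\lambda_0|$, the sequence ${\bf 1}_{n+\xi\geq0}/(\xi+n-\lambda_n)$ has norm at most $C/|\xi|$. Set
\[
{\mathcal K}a=C\,{\bf 1}_{|\xi|>K}|\xi|^{-1}(u^\sharp*a),\qquad b_K=\sum_{j\geq0}{\mathcal K}^j{\bf 1}_{|\xi|\leq K}.
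\]
Fix $\beta\in(1/2,1-\alpha)$. The norm of $\mathcal K$ on $H^\beta$ is at most $CK^{\alpha+\beta-1}\|u\|_{H^{-\alpha}}$. This is at most $1/2$ for $K\geq K_0$, where $K_0$ depends only on $\|u\|_{H^{-\alpha}}$. For such $K$, iteration shows that
\begin{equation}\label{compare}
0\leq a\in H^\beta,\quad a\leq M{\bf 1}_{|\xi|\leq K}+{\mathcal K}a\qquad\Longrightarrow\qquad a\leq Mb_K .
\end{equation}
In particular $|g_n|\leq b_{K_0}$ for all $n$.

Next we use the shift identity of \cite{GK}, which follows from the eigenvalue equation:
\[
(L_u-\lambda_{n-1}-1)(e_1f_{n-1})=-(u*g_{n-1})(-n)\,e_0 .
\]
We pair it with $f_p$, $p\neq n$. We have $|\lambda_p-\lambda_{n-1}-1|\geq|p-n|$ and $|\la f_p,1\ra|\leq b_{K_0}(p)$. Choosing the phases so that $\la e_1f_{n-1},f_n\ra\geq0$, we obtain
\[
\|g_n-g_{n-1}\|_{\ell^2}\leq2\sum_{p\neq n}|\la e_1f_{n-1},f_p\ra|\leq2\,(u^\sharp*b_{K_0})(n)\,(\la\cdot\ra^{-1}*b_{K_0})(n).
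\]
The two factors belong to $H^{-\alpha}$ and $H^\alpha$, so the right side is summable. Thus $\sup_\xi[g](\xi)\leq M$, with $M$ depending only on $\|u\|_{H^{-\alpha}}$.

Apply \eqref{compare} to the norm of $(g_{\min(n,N)}(\xi))_n$ and let $N\to\infty$. This gives $[g]\leq Mb_K$ for every $K\geq K_0$. Let $b(\xi)=\max_\pm[g](\pm\xi)$. The choice $K=K_0$ gives the $\ell^1$ bound. The norm of $\mathcal K$ on $\cB$ tends to $0$ as $K\to\infty$: this is clear if $u$ is a trigonometric polynomial, and follows in general from \eqref{adm}. Hence $b_K\in\cB$ for large $K$, and so $b\in\cB$.
\end{proof}

\begin{lem}\label{analytic}
Every $u^0\in W$ is the center of a ball of $W_\C$ on which all the $\lambda_n$ and $\Gamma_n(\xi,\eta)$ are holomorphic and
\[
[\Gamma]\leq b\otimes b,\qquad[\partial_l\Gamma]\leq C(b^l\otimes b+b\otimes b^{-l}),\qquad b^l(\xi)=\sum_q\frac{b(\xi-q)\,(b*b)(q-l)}{\la q\ra}.
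\]
Here $b\geq0$ is even, depends on $u$, and is bounded in $\cB$.
\end{lem}

\begin{proof}
Let $b_0$ be given by Lemma~\ref{majorant} at $u^0$. Let $G_n(z)$ be the matrix of $(L_{u^0}-\lambda_n-z)^{-1}$ at the frequencies $(n+\xi,n+\eta)$, extended by zero to $\Z^2$. Then $G_n=-\Gamma_n/z+G_n'$, where
\[
G_n'(z;\xi,\eta)=\sum_{q\neq0}{\bf 1}_{n+q\geq0}\frac{\Gamma_{n+q}(\xi-q,\eta-q)}{\lambda_{n+q}-\lambda_n-z}.
\]
We have $|\lambda_{n+q}-\lambda_n|\geq|q|$, and $\lambda_n-n$ has bounded variation. Hence, for $|z|=1/2$, both $[G]$ and $[G']$ are dominated by the symmetric kernel of
\[
{\mathcal G}a=Cb_0*\big(\la\cdot\ra^{-1}(b_0*a)\big).
\]
For $v\in W_\C$, the operator ${\mathcal N}a={\mathcal G}(v^\sharp*a)$ has norm at most $C\|v\|_W$ on $\cB$ and on $H^{1-\alpha}$, by \eqref{adm}. So the resolvent series $\sum_d(G_nv)^dG_n$ converges on $|z|=1/2$ for small $v$, uniformly in $n$. For real $v$ the circle encloses only the $n$-th eigenvalue, by continuity.

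Decompose $(G_nv)^dG_n$ according to the first occurrence of $\Gamma_n$. The term $(G_n'v)^dG_n'$ is holomorphic in $|z|\leq1/2$, so the Riesz formula gives
\[
\Gamma_n(u^0+v)=\frac1{2\pi i}\oint_{|z|=1/2}\ \sum_{d,d'\geq0}(G_n'v)^d\,\Gamma_n\,(vG_n)^{d'}\,\frac{dz}z .
\]
This defines the holomorphic extension, and proves $[\Gamma]\leq b\otimes b$ with $b=\sum_d{\mathcal N}^db_0$.

For real $u$, first order perturbation theory gives
\[
\partial_l\lambda_n=-\sum_\xi\Gamma_n(\xi,\xi+l),\qquad\partial_l\Gamma_n=G_n'(0)e_l\Gamma_n+\Gamma_ne_lG_n'(0),
\]
where everything is now evaluated at $u$. The first formula extends $\lambda_n$ holomorphically, with $[\lambda(u^0+v)-\lambda(u^0)]\leq C\|v\|_W$. On a smaller ball this is at most $1/4$. There $G_n'(0)$ is holomorphic and obeys the above bound with $b$ in place of $b_0$. The second formula therefore holds on this complex ball, and yields the estimate for $[\partial_l\Gamma]$.
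\end{proof}

\begin{proof}[Proof of Proposition~\ref{structure}]
{\bf First step: the vector field.}
Let $f$ be a normalized eigenfunction with eigenvalue $\lambda$, and let $h=\Pi_+(u\bar f)$. Then
\begin{equation}\label{fh}
Df=(u+\lambda)f-\bar h,\qquad D|f|^2=fh-\overline{fh}.
\end{equation}
Since $\nabla\lambda_n=-|f_n|^2$, the Hamiltonian vector field of $\sum\theta_n\gamma_n$ is
\begin{equation}\label{X}
X=\partial_x\sum_{n\geq1}\theta_n\big(|f_{n-1}|^2-|f_n|^2\big).
\end{equation}
The series is dominated in Fourier variables by $Cb*b$, so it converges in $\cB$. By \eqref{fh}, $\Pi_+\partial_x|f_n|^2=iP_n\Pi_+u$, where $P_n=f_n\Pi_+\bar f_n$ has entries $\sum_{q>n}\Gamma_n(j-q,k-q)$. Thus $X$ has the stated form, with $A=\sum\theta_n(P_{n-1}-P_n)$. Lemma~\ref{analytic} gives \eqref{Abound} with $a=Cb*b$. By \eqref{adm}, $X$ has locally a bounded holomorphic extension with values in $W_\C$, so it is locally Lipschitz.

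If $W=H_0^0$, (F3) shows that the integral curves of $X$ are the curves $u(t)=S_{t\theta}u$. They stay in compact sets, hence are global. By density and continuity, the equation $u(t)=u+\int_0^tX(u(t'))dt'$ holds in $H_0^{-\alpha}$ for all $u\in H_0^{-\alpha}$. It remains to prove that $u(t)$ is continuous in $W$ when $u\in W$.

{\bf Second step: propagation of $W$.}
We use a Lax pair, analogous to the one for the generating function in \cite{GK}. By \eqref{fh}, $L_uT_f=T_f(D+\lambda)-T_h^*$ as operators from $\Pi H^{1-\alpha}$ to $\Pi H^{-\alpha}$. Consequently
\[
T_fT_f^*L_u-L_uT_fT_f^*=T_{fh}^*-T_{fh}=-T_{D|f|^2}.
\]
The operator $T_{e_1f}T_{e_1f}^*=T_fT_f^*-\la\cdot,f\ra f$ has the same commutator with $L_u$. Therefore $\partial_tL_{u(t)}=BL_{u(t)}-L_{u(t)}B$, where
\[
B=i\sum_{n\geq1}\theta_n\big(T_{e_1f_{n-1}}T_{e_1f_{n-1}}^*-T_{f_n}T_{f_n}^*\big).
\]
Its entries are
\begin{equation}\label{B}
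B_{p+\xi,p+\eta}=i\sum_{q\in\Z}\ \sum_{1\leq n\leq p+q}\theta_n(\Gamma_{n-1}-\Gamma_n)(\xi-q,\eta-q).
\end{equation}
By Lemma~\ref{analytic} for $\cB=H^{1-\alpha}$, the skew-adjoint operator $B$ is bounded on $\Pi H^{1-\alpha}$ and on $\Pi H^{-\alpha}$, continuously in $t$. So the solutions of $\partial_tf_p=Bf_p$ remain normalized eigenfunctions. We take the initial phases from Lemma~\ref{majorant} and set $a(t,\xi)=\max_\pm[g(t)](\pm\xi)$.

As a sequence in $p$, \eqref{B} has norm at most $2\|\theta\|_{\ell^\infty}\sum_q[\Gamma](\xi-q,\eta-q)$. The orbit is bounded in $H^{-\alpha}$, so the $\ell^1$ bound of Lemma~\ref{majorant} holds on it with a single constant $M$. As $\Gamma$ does not depend on the phases, Gronwall's lemma (applied first to $p\leq N$) shows that $\|a(t)\|_{\ell^1}$ is locally bounded. Using now $[\Gamma]\leq a\otimes a$, we get for $t\geq0$
\[
a(t)\leq a(0)+C\int_0^ta(t')^{*3}dt',\qquad C=2\|\theta\|_{\ell^\infty}.
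\]
For $2CM^2t<1$, the corresponding equality is solved by
\[
\bar a(t)=\sum_{j\geq0}\binom{2j}j\Big(\frac{Ct}2\Big)^ja(0)^{*(2j+1)},
\]
and this series converges in $\cB$ by \eqref{radius}. Gronwall's lemma for $\|(a-\bar a)_+\|_{\ell^1}$ gives $a\leq\bar a$. By \eqref{X}, $|\partial_tu_k|\leq C|k|(\bar a*\bar a)(k)$. Thus $u(t)$ is Lipschitz in $W$ on a time interval which depends only on $M$ and $\theta$. Iterating, and changing $\theta$ into $-\theta$, we reach all times.
\end{proof}

\section{Proof of Theorem~\ref{main} (i)}\label{s3}
In this section we assume \eqref{H} and $\cD(\sigma)<\infty$. The theorem will follow from the next statement.

\begin{prop}\label{quasi}
For every $\theta$, the measure $(S_\theta)_*\mu$ is equivalent to $\mu$.
\end{prop}

We first choose the algebra.

\begin{lem}\label{algebra}
The weight $\Psi(k)=\psi(k)+\la k\ra^{1-\eps}\sigma_k^{-2}$ defines an admissible space $\cB$, and $\int\|u\|_W^2d\mu<\infty$.
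\end{lem}

\begin{proof}
We have $\sum p_k\Psi(k)<\infty$, which gives the last assertion and $\Psi(k)\leq C/p_k$. Since $|\log(\sigma_k/\sigma_1)|\leq\sqrt{k\psi(1)}$, the weight is subexponential. By \eqref{A}, $\cB\subset H^{(1+\eps)/2}\subset\ell^1$. It remains to prove \eqref{adm} for $a,b\geq0$. Write
\[
\|a\|_\cB^2=\|a\|_\psi^2+\|a_*\|_{\ell^2}^2,\qquad a_*(k)=\la k\ra^{(1-\eps)/2}\sigma_k^{-1}a(k).
\]
Then $\|a\|_\psi$ is the Hilbert-Schmidt norm of $(w(m,n)a(m-n))_{m,n\geq1}$.

If $m-n=\xi+\eta$ with $m,n\geq1$, one of $n+\xi$, $n+\eta$ is at least $1$. Hence
\[
(a*b)(m-n)\leq\sum_{j\geq1}\big(a(m-j)b(j-n)+b(m-j)a(j-n)\big).
\]
Together with $w(m,n)\leq w(m,j)+w(j,n)+w(m,j)w(j,n)$, this gives
\[
\|a*b\|_\psi\leq2\big(\|a\|_\psi\|b\|_{\ell^1}+\|a\|_{\ell^1}\|b\|_\psi+\|a\|_\psi\|b\|_\psi\big).
\]
Next consider $(a*b)_*(\xi)$ for $\xi\neq0$, the value at $0$ being harmless. By symmetry we keep only the terms $a(\xi-\eta)b(\eta)$ with $|\eta|\geq|\xi-\eta|$. Then $\xi\eta>0$ and $|\xi|\leq2|\eta|$. These terms contribute at most
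\[
2\sum_{\eta:\ \xi\eta>0}\big(1+w(|\xi|,|\eta|)\big)a(\xi-\eta)b_*(\eta),
\]
whose $\ell^2$ norm is at most $2(\|a\|_{\ell^1}+\|a\|_\psi)\|b_*\|_{\ell^2}$. So $\cB$ is an algebra.

Finally, in $\la\xi\ra^{-1}\sum_\eta\la\eta\ra a(\eta)b(\xi-\eta)$, the terms with $|\eta|\leq2\la\xi\ra$ contribute at most $2a*b$. For the others $|\xi-\eta|\geq|\eta|/2>\la\xi\ra$, and \eqref{H} gives
\[
\la\eta\ra a(\eta)b(\xi-\eta)\leq C|\eta|^\eps\sigma_\eta\sigma_{\xi-\eta}\,a_*(\eta)b_*(\xi-\eta)\leq C\sigma_\xi\,a_*(\eta)b_*(\xi-\eta).
\]
They contribute at most $C\sqrt{p_\xi}\,\|a\|_\cB\|b\|_\cB$, and the sequence $\sqrt p$ belongs to $\cB$.
\end{proof}

The next lemma is a local bound for Gaussian divergences which does not depend on the dimension. For a vector field or a matrix field $B$ on $\R^N$ we set, respectively,
\[
\delta B=\sum_j(y_j-\partial_{y_j})B_j,\qquad\delta^2B=\sum_{j,k}(y_j-\partial_{y_j})(y_k-\partial_{y_k})B_{jk}.
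\]

\begin{lem}\label{rotation}
Let $y$ be a standard Gaussian vector in $\R^N$. Let $\|\cdot\|$ be a Hilbert norm on $\R^N$, extended to $\C^N$, and let $y^0\in\R^N$ and $M$ satisfy $\E\|y\|^2+\|y^0\|^2\leq M^2$. Let $B$ be holomorphic on the complex ball of center $y^0$ and radius $4\varrho$. Assume that its values are vectors ($k=1$) or symmetric matrices ($k=2$) of Euclidean, respectively Hilbert-Schmidt, norm at most $1$. Then
\[
\big\|{\bf 1}_{\|y-y^0\|<\varrho}\,\delta^kB\big\|_{L^q}\leq C(M,\varrho)\,q,\qquad q\geq2 .
\]
\end{lem}

\begin{proof}
Let $B=\sum_dB_d$ be the Taylor expansion at $y^0$. By Cauchy's estimate, $B_d$ has norm at most $2^{-d}$ on the ball of radius $2\varrho$. Let $z$ be an independent copy of $y$, and put
\[
y_\phi=y\cos\phi-z\sin\phi,\qquad z_\phi=y\sin\phi+z\cos\phi .
\]
Set $Q_d(\phi)=B_d(y_\phi)\cdot z_\phi$ if $k=1$, and $Q_d(\phi)=B_d(y_\phi)\cdot(z_\phi\otimes z_\phi-I)$ if $k=2$. Let $E$ be the event $\{\|y-y^0\|<\varrho,\ \|z\|\leq C_0M\}$, where $C_0$ is a large absolute constant. There is $\phi_0(M,\varrho)>0$ such that $\|y_\phi-y^0\|\leq2\varrho$ on $E$ for $|\phi|\leq\phi_0$. Since $y_\phi$ and $z_\phi$ are independent, hypercontractivity in $z_\phi$ gives
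\[
\|{\bf 1}_EQ_d(\phi)\|_{L^q}\leq Cq2^{-d},\qquad|\phi|\leq\phi_0 .
\]
Now $Q_d$ is a trigonometric polynomial of degree at most $d+2$. For such polynomials the Markov inequality on an arc (Videnskii's inequality, see \cite{BE}) reads $|Q^{(k)}(0)|\leq C(\phi_0)(d+2)^{2k}\sup_{|\phi|\leq\phi_0}|Q|$. By duality it also holds with values in $L^q$. Hence
\[
\|{\bf 1}_EQ_d^{(k)}(0)\|_{L^q}\leq Cq(d+2)^42^{-d}.
\]
For $k=1$ we have $Q_d'(0)=B_d\cdot y-B_d'[z]\cdot z$. For $k=2$,
\[
Q_d''(0)=(B_d''[z,z]-B_d'[y])\cdot(z\otimes z-I)-4B_d'[z]\cdot(y\otimes z)+2B_d\cdot(y\otimes y-z\otimes z).
\]
In both cases $P=Q_d^{(k)}(0)$ is a polynomial of degree at most $4$ in $z$, and $\E_zP=k\,\delta^kB_d$. For such polynomials $(\E_z|P|^2)^{1/2}\leq C\E_z|P|$. By the Cauchy-Schwarz inequality, $\E_z|P|\leq2\E_z(|P|{\bf 1}_{\|z\|\leq C_0M})$ if $C_0$ is large. Thus ${\bf 1}_{\|y-y^0\|<\varrho}|\delta^kB_d|\leq2\E_z({\bf 1}_E|P|)$. We take $L^q$ norms and sum over $d$.
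\end{proof}

\begin{proof}[Proof of Proposition~\ref{quasi}]
We may assume $|\theta_n|\leq\pi$. We apply Proposition~\ref{structure} in the space of Lemma~\ref{algebra}. Fix $u^0\in W$, and let $5\varrho$ be the radius of the corresponding complex ball. Let $S_t^N$ be the flow on $W$ of $X^N(u)=\pi_NX(\pi_Nu)$, for $N$ so large that $\|u^0-\pi_Nu^0\|_W<\varrho$.

{\bf First step: the divergence of $X^N$.}
Let $y\in\R^{2N}$ consist of the real and imaginary parts of $\sqrt2u_j/\sigma_j$, $1\leq j\leq N$. Under $\mu$ it is a standard Gaussian vector. In these coordinates $X^N=M(y)y$, where $M$ is the real form of the complex matrix $(iA_{jk}\sigma_k/\sigma_j)$. Hence
\[
\delta X^N=\delta^2M^{\rm sym}+\delta Y,\qquad Y_j=\sum_k\partial_{y_k}M_{jk}.
\]
As $A$ is Hermitian, the symmetric part $M^{\rm sym}$ and the vector $Y$ are the real forms of
\[
\frac i2A_{jk}\Big(\frac{\sigma_k}{\sigma_j}-\frac{\sigma_j}{\sigma_k}\Big)\qquad\text{and}\qquad\frac{i\sqrt2}{\sigma_j}\sum_{k=1}^N\sigma_k^2\,\partial_{-k}A_{jk}.
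\]
They extend holomorphically if we replace $\overline{A_{jk}}$ by $A_{kj}$. By \eqref{Abound}, the Hilbert-Schmidt norm of $M^{\rm sym}$ is at most $C\|a\|_\psi$. By \eqref{Abound} and \eqref{A},
\[
\sum_{k\geq1}\sigma_k^2\big(|\partial_{-k}A_{jk}|+|\partial_kA_{kj}|\big)\leq2\sum_\eta a(j-\eta)a(\eta)\sum_{k\geq1}\frac{\sigma_k^2}{\la\eta-k\ra}\leq C(a*a)(j),
\]
so $|Y|\leq C\|a*a\|_\cB$. Lemma~\ref{rotation}, with the norm of $W$, now gives
\begin{equation}\label{Lq}
\big\|{\bf 1}_{\|u-u^0\|_W<\varrho}\,\delta X^N\big\|_{L^q(d\mu)}\leq C_1q,\qquad q\geq2,
\end{equation}
with $C_1$ independent of $N$.

{\bf Second step: short times.}
Let $U\subset W$ be the ball of center $u^0$ and radius $\varrho/2$. Choose $t_0\in(0,1/(4C_1)]$ such that $S_t^NU$ and $S_{t\theta}U$ stay in the ball of radius $\varrho$ for $|t|\leq t_0$. For these times, Gronwall's lemma gives $S_t^Nu\to S_{t\theta}u$ in $W$ for each $u\in U$.

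For a Borel set $E\subset U$, let $m(t)=\mu(S_t^NE)$. The change of variables formula and \eqref{Lq} give
\[
|m'(t)|=\Big|\int_{S_t^NE}\delta X^Nd\mu\Big|\leq C_1q\,m(t)^{1-1/q}.
\]
Hence $m(0)^{1/q}\leq m(t)^{1/q}+1/4$. So if $O$ is open and $\mu(O)\leq4^{-q}$, then $\mu\{u\in U:S_t^Nu\in O\}\leq2^{-q}$. By Fatou's lemma the same bound holds for $S_{t\theta}$. By outer regularity, $U\cap S_{t\theta}^{-1}(E_0)$ is null for every null set $E_0$ and $|t|\leq t_0$.

{\bf Third step: time one.}
Cover $W$ by countably many such balls $U_i$, with times $t_i$. For $u\in W$, the path $(S_{t\theta}u)_{0\leq t\leq1}$ is compact in $W$. So there are $J$ and $i_0,\dots,i_{J-1}$ such that $S_{j\theta/J}u\in U_{i_j}$ and $1/J\leq t_{i_j}$ for all $j<J$. For each of these countably many choices, $J$ applications of the second step show that the corresponding $u$ with $S_\theta u\in E_0$ form a null set. Thus $(S_\theta)_*\mu\ll\mu$. The converse follows by using $-\theta$.
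\end{proof}

To finish the proof of (i), set $\rho_\sigma=\int(S_\theta)_*\mu\,d\theta$, where $d\theta$ is the Haar probability measure. By Proposition~\ref{quasi}, $\rho_\sigma$ and $\mu$ have the same null sets. For a bounded Borel function $F$,
\[
\int F\circ\Phi_t\,d\rho_\sigma=\iint F(S_{\theta+t\omega(u)}u)\,d\theta\,d\mu(u)=\int F\,d\rho_\sigma ,
\]
so $\rho_\sigma$ is invariant. \qed

\section{Deterministic results on the flow of the lowest eigenvalue}\label{s4}
In this section and the next we assume only \eqref{A}. Fix an even integer $r>1/\eps$ and $\alpha\in(1/2-1/r,1/2)$. Let $\cX$ be the space of real zero mean $u\in\ell^r$. Then $\mu(\cX)=1$ and $\cX\subset H_0^{-\alpha}$. Let $\ell^r_1$ be the space of $f$ with $\la\cdot\ra\hat f\in\ell^r$. It is a Banach algebra contained in $H^{1-\alpha}$, and it embeds compactly in $\ell^1$.

For a ball $U$, we write $jU$ for the concentric ball with $j$ times the radius. For a matrix $R$ we set $\|R\|_{\mathcal C}=\sum_k\sup_{m-n=k}|R_{mn}|$. We study $\cT_t=S_{(t,t,\dots)}$. As $\sum\gamma_n=-\lambda_0$, this is the flow of $\partial_x|f_0|^2$.

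\begin{prop}\label{backlund}
Every point of $\cX$ is the center of a ball $U$, of radius $\varrho$, such that the following holds for all small $t\neq0$. For $u\in8U$ we have $\|\cT_tu-u\|_{\ell^r}\leq\varrho$ and $\Pi_+\cT_tu=R\,\Pi_+u$, where the matrix $R=R^t(u)$ has these properties.
\begin{itemize}
\item[(R1)] $R$ is holomorphic on the complex ball $8U$. There $|R_{mn}|\leq b(m-n)$, with $b=b_u$ bounded in $\ell^r_1$. For real $u\in8U$ we have $\|\partial_lR\|_{\mathcal C}\leq C/|l|$. For $u\in4U$ we have $R^{-t}(\cT_tu)=R^t(u)^*$.
\item[(R2)] Fix $u\in U$ and let $k=m-n$. As $m,n\to\infty$ and $k\to\pm\infty$, $|k|\partial_kR_{mn}$ converges to a limit $c_\pm$, with $|c_\pm|\geq|t|/2$. If in addition $n\geq|k|$, then $\|\partial_k\partial_nR\|_{\mathcal C}=o(1/|k|)$.
\item[(R3)] If $t$ avoids a countable set, then for each $k\neq0$, $R_{m,m-k}$ has a nonzero limit as $m\to\infty$, for $\mu$ almost every $u\in U$.
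\end{itemize}
\end{prop}

We shall use twice the fact that a real analytic function $G\not\equiv0$ on a connected open subset of $\cX$ vanishes only on a $\mu$-null set. Indeed, its zero set lies in a countable union of sets $\{G_1=0,\ \partial G_1\neq0\}$, where $G_1$ is a partial derivative of $G$ and $\partial$ is the derivative along a real coordinate. Each of these sets is null by Fubini's theorem.

Let $\lambda=\lambda_0$ and $f=f_0$, with the phase fixed by $\la f,1\ra>0$.

\begin{lem}\label{ground}
The map $u\mapsto f$ is analytic from $\cX$ to $\ell^r_1$, and $\|\partial_kf\|_{\ell^1}\leq C/|k|$ locally uniformly in $u$. For each fixed $u$ we have, in $\ell^1$,
\begin{align}
|k|\,\partial_kf&={\bf 1}_{k>0}\,e_kf+o(1)&&\text{as }|k|\to\infty,\label{d1}\\
|k|\,\partial_k\partial_nf&=o(1)&&\text{as }|k|,|k+n|\to\infty\text{ with }|n|\geq|k|.\label{d2}
\end{align}
\end{lem}

\begin{proof}
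Since $f\in H^{1-\alpha}\subset\ell^1$, the eigenvalue equation gives $f\in\ell^r_1$. The operator $L'=\Pi_+(L_u-\lambda):\Pi_+\ell^r_1\to\Pi_+\ell^r$ is a compact perturbation of $D$. An element of its kernel annihilates the nonnegative form of $L_u-\lambda$, so it is a multiple of $f$ with zero mean, hence zero. Thus $L'$ is invertible. By Lemma~\ref{analytic} $\lambda$ is analytic, and therefore so are
\[
\varphi=f/\la f,1\ra=1+(L')^{-1}\Pi_+u\qquad\text{and}\qquad f=\varphi/\|\varphi\|_{L^2}.
\]
Note that $(L')^{-1}$ is compact from $\Pi_+\ell^r$ to $\ell^1$.

As $|f|^2\in\ell^r_1$, the numbers $k\partial_k\lambda=-k\la e_kf,f\ra$ are bounded and tend to $0$. We have $L'\partial_k\varphi=\Pi_+((e_k+\partial_k\lambda)\varphi)$. For $k>0$, \eqref{fh} gives $L'(e_k\varphi)=ke_k\varphi-\Pi_+(e_k\bar h_1)$, where $h_1=\Pi_+(u\bar\varphi)\in\ell^r$. Hence
\[
L'\big(|k|\partial_k\varphi-{\bf 1}_{k>0}e_k\varphi\big)=|k|(\partial_k\lambda)\Pi_+\varphi+
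\begin{cases}\Pi_+(e_k\bar h_1),&k>0,\\ |k|\,\Pi_+(e_k\varphi),&k<0.\end{cases}
\]
The right side is bounded in $\ell^r$, locally uniformly in $u$, and tends weakly to $0$. This proves the bound and \eqref{d1} for $\varphi$. They imply that $k\partial_k\|\varphi\|_{L^2}^2$ is bounded and tends to $0$, so they also hold for $f$. In particular, for both signs of $k$,
\begin{equation}\label{d3}
|k|\,\partial_k|f|^2=e_k|f|^2+o(1).
\end{equation}

In the regime of \eqref{d2}, it follows that $\partial_k\partial_n\lambda=-\la e_n\partial_k|f|^2,1\ra=o(1/|k|)$. Moreover
\[
L'\partial_k\partial_n\varphi=\Pi_+\big((e_k+\partial_k\lambda)\partial_n\varphi+(e_n+\partial_n\lambda)\partial_k\varphi+(\partial_k\partial_n\lambda)\varphi\big).
\]
After multiplication by $|k|$, the right side is a bounded multiple of $\Pi_+(e_{k+n}\varphi)$ plus $o(1)$, so it tends weakly to $0$. This proves \eqref{d2} for $\varphi$. It follows for $f$, since products of two first derivatives are $O(1/|kn|)$.
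\end{proof}

\begin{proof}[Proof of Proposition~\ref{backlund}]
Choose $U$ so that $f$ and $\bar f$ have bounded holomorphic extensions to the complex ball $8U$, and so that the bound of Lemma~\ref{ground} is uniform on the real ball $8U$. Put
\[
c=e^{it}-1,\qquad d=1-c\,\Pi_+|f|^2,\qquad\tilde f=f/d,\qquad\tilde u=u-Dd/d-\overline{Dd/d}.
\]
For small $t$, $1/d$ is given by a Neumann series in $\ell^r_1$. We claim that $\tilde u=\cT_tu$. (This is a B\"acklund transformation, in the spirit of \cite{Na}.)

Since $c+\bar c+|c|^2=0$ and $\|f\|_{L^2}=1$, we have $c\bar d+\bar cd+|c|^2|f|^2=0$. Dividing by $c$ and by $|d|^2$ gives
\[
\bar d+\bar c|f|^2=e^{-it}d,\qquad c/d+\bar c/\bar d+|c|^2|\tilde f|^2=0 .
\]
The second identity yields $\|\tilde f\|_{L^2}=1$ and $\Pi_+|\tilde f|^2=e^{it}d^{-1}\Pi_+|f|^2$. By \eqref{fh} we have $Dd=-cfh$, and the first identity gives
\[
(D-\tilde u-\lambda)\tilde f=-\frac{\bar h}{|d|^2}\big(\bar d+\bar c|f|^2\big)=-e^{-it}\,\overline{h/d}.
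\]
The right side has only negative frequencies, so $L_{\tilde u}\tilde f=\lambda\tilde f$. The eigenvalues are continuous in $t$ and separated by at least $1$, so $\tilde f$ is the ground state of $\tilde u$. Finally
\[
\partial_t\Pi_+\tilde u=-D(\partial_td/d)=\partial_x\Pi_+|\tilde f|^2 .
\]
The claim follows from Proposition~\ref{structure} in $H_0^{-\alpha}$.

Since $\Pi_+\tilde u=\Pi_+u+c\tilde fh$, we can take $R=I+c\tilde f\,\Pi_+\bar f$, that is,
\begin{equation}\label{R}
R_{mn}=\delta_{mn}+c\sum_{j\geq1}\widehat{\tilde f}(m-j)\,\widehat{\bar f}(j-n).
\end{equation}
The function $d$ associated with $(\tilde u,-t)$ is $1-\bar c\,\Pi_+|\tilde f|^2=1/d$. Hence $R^{-t}(\tilde u)=I+\bar cf\,\Pi_+\overline{\tilde f}=R^*$. The other assertions of (R1), and the last one of (R2), follow from \eqref{R}, Lemma~\ref{ground} and the Leibniz rule in the algebra $\ell^1$.

Let $G=1+c|f|^2/d$. By \eqref{d1} and \eqref{d3},
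\[
|k|\,\partial_k\tilde f={\bf 1}_{k>0}\,e_kG\tilde f+o(1),\qquad|k|\,\partial_k\bar f={\bf 1}_{k<0}\,e_k\bar f+o(1).
\]
Inserting this in \eqref{R}, we obtain the limits $c_+=c\la G\tilde f,f\ra$ and $c_-=c\la\tilde f,f\ra$. Both equal $it+O(t^2)$, which proves (R2).

For fixed $k\neq0$, \eqref{R} gives $R_{m,m-k}\to\hat G(k)$. The $k$-th Fourier coefficient of $|f|^2$ is analytic on $\cX$, and its derivative $\partial_k$ at $u=0$ is $1/|k|$. So it is nonzero at some point of $U$. At that point $\hat G(k)$ is a nonzero analytic function of $t$. Hence, outside a countable set of $t$, no $\hat G(k)$ vanishes identically on $U$. This proves (R3).
\end{proof}

\section{Proof of Theorem~\ref{main} (ii)}\label{s5}
We assume that $\mu$ is not singular with respect to an invariant probability measure $\rho$, and we prove that $\cD(\sigma)<\infty$. Increasing $\alpha$, we may view $\rho$ as a measure on $H_0^{-\alpha}$.

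\begin{lem}\label{weyl}
Let $\Omega$ be the set of $u\in H_0^{-\alpha}$ whose frequencies $\omega_n$ are rationally independent. Then $\mu(\Omega)=1$. The restriction to $\Omega$ of any finite invariant measure is invariant under all the $S_\theta$.
\end{lem}

\begin{proof}
The functions $\omega_n=n+2\sum_{j<n}\lambda_j$ are analytic. A nontrivial finite integer combination of them does not vanish identically on $H_0^{-\alpha}$, by (F2) and the invertibility of $(\min(n,k))_{n,k\leq N}$. By density it does not vanish identically on $\cX$. Hence $\mu(\Omega)=1$.

The set $\Omega$ is invariant. For $u\in\Omega$ and $F$ bounded and continuous, Weyl's theorem gives $T^{-1}\int_0^TF(\Phi_tu)dt\to\int F(S_\theta u)d\theta$. Integrating in $u$ proves the second assertion.
\end{proof}

Let $\rho'=\rho|_\Omega$. There is a nonzero $\phi\geq0$ in $L^1(d\rho')$ with $\mu\geq\phi\rho'$. We apply Proposition~\ref{backlund} at a point of the support of $\phi\rho'$ in $\cX$. We have $(\cT_{-t})_*\mu\geq(\phi\circ\cT_t)\rho'$, and $\phi\circ\cT_t\to\phi$ in $L^1(d\rho')$ as $t\to0$. So we can fix a small $t\neq0$, allowed in (R3), such that $\nu={\bf 1}_U\min(\phi,\phi\circ\cT_t)\rho'$ is not zero. With $\cT=\cT_t$,
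\begin{equation}\label{nu}
\nu\leq\mu|_U,\qquad\cT_*\nu\leq\mu|_{2U}.
\end{equation}

Set $\vartheta_{mn}=(\sigma_n^2-\sigma_m^2)/(\sigma_n^2+\sigma_m^2)$. Then $|\vartheta_{mn}|\leq1$ and
\begin{equation}\label{theta}
\frac{1+\vartheta_{mn}}{\sigma_n^2}=\frac{1-\vartheta_{mn}}{\sigma_m^2}\leq\frac1{\sigma_m\sigma_n}.
\end{equation}
We introduce the functions
\[
F_m=\sum_{n\geq1}\vartheta_{mn}R_{mn}u_n,\qquad\Lambda_m=\sum_{n\geq1}\vartheta_{mn}^2|R_{mn}|^2,\qquad\Xi_m=\frac{|F_m|^2}{\sigma_m^2}+\Lambda_m .
\]
The following upper bound is the heart of the proof.

\begin{prop}\label{key}
There is $C$ such that, for every finitely supported sequence $0\leq\tau_m\leq1$,
\[
\sum_m\int\min(\Xi_m,\tau_m)\,d\nu\leq C\sqrt\Sigma,\qquad\text{where }\Sigma=1+\sum_m\tau_m .
\]
\end{prop}

For a vector field $Z=(Z_n)_{n\geq1}$ we set $Z_{-n}=\overline{Z_n}$, $\partial Z=(\partial_lZ_n)_{n,l\neq0}$ and
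\[
\delta Z=2\,{\rm Re}\sum_{n\geq1}\Big(\frac{\overline{u_n}Z_n}{\sigma_n^2}-\partial_nZ_n\Big).
\]
This is the Gaussian divergence in the variables $u_n$. We write $\|M\|_{\mathcal S}^2=\sum|l/n|^{2\alpha}|M_{nl}|^2$ for the squared Hilbert-Schmidt norm on $H^{-\alpha}$.

\begin{lem}\label{skorokhod}
Let $Z$ be a vector field on $3U$ with $C^1$ components, such that the series $\delta Z$ converges pointwise. Assume that on $3U$
\[
\sum_n\frac{|Z_n|^2}{\sigma_n^2}+\|\partial Z\|_{\mathcal S}^2\leq C\Sigma,\qquad\|Z\|_{\ell^r}+\|\partial Z\|_{\ell^r\to\ell^r}\leq C .
\]
Then $\int_{2U}|\delta Z|^2d\mu\leq C'\Sigma$.
\end{lem}

\begin{proof}
By Fatou's lemma we may replace $Z$ by $\pi_NZ$. As $r$ is even, there is a smooth function $\chi$ on $\cX$ with bounded differential, equal to $1$ on $2U$ and supported in $3U$. Gaussian integration by parts gives the standard identity (see \cite{Nu})
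\[
\int|\delta(\chi Z)|^2d\mu=\int\Big(2\chi^2\sum_{n\geq1}\frac{|Z_n|^2}{\sigma_n^2}+{\rm tr}\big((\partial(\chi Z))^2\big)\Big)d\mu .
\]
The trace equals $\chi^2{\rm tr}((\partial Z)^2)+2\chi\,d\chi(\partial Z\cdot Z)+(d\chi(Z))^2$, and $|{\rm tr}((\partial Z)^2)|\leq\|\partial Z\|_{\mathcal S}^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
All the bounds below are uniform on $4U$ and independent of $(\tau_m)$. Call a matrix $K$ a {\it remainder} if its $l$-th column has $\ell^r$ norm at most $C/|l|$ for every $l$. A remainder is bounded on $\ell^r$. It also satisfies $\|K\|_{\mathcal S}\leq C$, since $\ell^r\subset H^{-\alpha}$ and $\alpha<1/2$.

Let $\kappa_m=(1+\Xi_m/\tau_m)^{-1/2}$, with $\kappa_m=0$ if $\tau_m=0$. We define three vector fields by
\[
V_m=\kappa_mF_m,\qquad\tilde V=V\circ\cT^{-1},\qquad Z_n=\sum_m(1+\vartheta_{mn})\overline{R_{mn}}\,V_m .
\]

{\bf First step: Lemma~\ref{skorokhod} applies to $Z$ and $\tilde V$.}
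Since $\kappa_m^2\Xi_m\leq\tau_m$, we have $|V_m|\leq\sigma_m\sqrt{\tau_m}$. By \eqref{theta}, $|Z_n|/\sigma_n\leq\sum_mb(m-n)\sqrt{\tau_m}$. As $b\in\ell^1$ and $\sigma\in\ell^r$, the fields themselves obey the required bounds. We also have
\begin{equation}\label{HS}
\sum_{m,n}\Big(\frac nm\Big)^{\pm2\alpha}\kappa_m^2\vartheta_{mn}^2|R_{mn}|^2\leq2\sum_m\tau_m+C\sum_k|k|\,b(k)^2\leq C\Sigma .
\end{equation}
The first term accounts for $1/2\leq n/m\leq2$. For the other pairs we used $\min(m,n)<|k|$, where $k=m-n$, and $\sum_{1\leq j<|k|}(2|k|/j)^{2\alpha}\leq C|k|$.

By (R1), $\partial_lF_m-{\bf 1}_{l>0}\vartheta_{ml}R_{ml}$ is a remainder, and
\[
|F_m|\,|\partial_l\Lambda_m|\leq C|F_m|\sqrt{\Lambda_m}/|l|\leq C\sigma_m\Xi_m/|l| .
\]
For $\tau_m>0$ we have $\partial_l\kappa_m=-\kappa_m\partial_l\Xi_m/(2(\tau_m+\Xi_m))$. It follows that
\begin{equation}\label{dV}
\partial_lV_m=\kappa_m(E_{ml}+K_{ml}),
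\end{equation}
where $K$ is a remainder and, for $n\geq1$,
\[
E_{mn}=(1-s_m)\vartheta_{mn}R_{mn},\quad|E_{m,-n}|=s_m|\vartheta_{mn}R_{mn}|,\quad s_m=\frac{|F_m|^2}{2\sigma_m^2(\tau_m+\Xi_m)}\leq\frac12 .
\]
By \eqref{HS}, $\|\partial V\|_{\mathcal S}^2\leq C\Sigma$. Also $\partial V$ is bounded on $\ell^r$.

Matrices dominated by $2b(\pm(m-n))$ are bounded on $\ell^r$ and on $H^{-\alpha}$. Up to a remainder, $\partial Z$ is the product of such a matrix with $\partial V$. By (R1), the Jacobian matrix of $\cT^{-1}$ at $\tilde u=\cT u$ is given, for $m\geq1$, by
\begin{equation}\label{jac}
\frac{\partial u_l}{\partial\tilde u_m}={\bf 1}_{l>0}\overline{R_{ml}}+K'_{lm},
\end{equation}
with $K'$ a remainder, and by conjugation for $m\leq-1$. So it is also bounded on $\ell^r$ and $H^{-\alpha}$. This gives the required bounds on $\partial Z$ and $\partial\tilde V$; note that $\cT^{-1}(3U)\subset4U$. The series $\delta Z$ converges absolutely, by \eqref{theta} and (R1), because only finitely many $V_m$ are nonzero. Lemma~\ref{skorokhod} and \eqref{nu} now give
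\begin{equation}\label{upper}
\int\big|(\delta\tilde V)\circ\cT-\delta Z\big|\,d\nu\leq C\sqrt\Sigma .
\end{equation}

{\bf Second step: the difference of the divergences.}
By \eqref{theta},
\[
\sum_n\frac{\overline{u_n}Z_n}{\sigma_n^2}=\sum_m\frac{\overline{(\tilde u_m-F_m)}\,V_m}{\sigma_m^2}.
\]
Together with \eqref{jac}, this shows that $\frac12((\delta\tilde V)\circ\cT-\delta Z)$ is the real part of
\begin{multline*}
\sum_m\kappa_m\frac{|F_m|^2}{\sigma_m^2}+\sum_{m,n\geq1}\vartheta_{mn}\overline{R_{mn}}\,\partial_nV_m\\
-\sum_{m\geq1,\ l\neq0}\partial_lV_m\,K'_{lm}+\sum_{m,n\geq1}(1+\vartheta_{mn})\,\overline{\partial_{-n}R_{mn}}\,V_m .
\end{multline*}
By \eqref{dV}, \eqref{HS} and the Cauchy-Schwarz inequality, the second sum equals $\sum\kappa_m(1-s_m)\Lambda_m+O(\sqrt\Sigma)$. The third is bounded by $\|\partial V\|_{\mathcal S}\|K'\|_{\mathcal S}\leq C\sqrt\Sigma$. In the fourth, $(1+\vartheta_{mn})|V_m|\leq\sigma_n$, so it is bounded by $C\sum\sigma_n/n<\infty$. Therefore
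\[
(\delta\tilde V)\circ\cT-\delta Z\geq\sum_m\kappa_m\Xi_m-C\sqrt\Sigma .
\]
Since $\kappa_m\Xi_m\geq2^{-1/2}\min(\Xi_m,\tau_m)$, the proposition follows from \eqref{upper}.
\end{proof}

We now need lower bounds on $\Xi_m$. For functions $G_m$ on $U$ and numbers $a_m\geq0$, we write $G_m\succeq a_m$ if
\[
\lim_{\eta\to0}\ \limsup_{m\to\infty}\ \mu\{u\in U:\ |G_m(u)|<\eta a_m\}=0 .
\]
For families with a second index $n$, we require this uniformly in $n$. To check it, it suffices that every sequence of pairs $(m,n)$ with $m\to\infty$ have a subsequence along which it holds. We record two properties:
\begin{align}
G_{mn}\succeq a_{mn},\ \ \sum_na_{mn}^2<\infty\quad&\Longrightarrow\quad\sum_n|G_{mn}|^2\succeq\sum_na_{mn}^2,\label{average}\\
\Xi_m\succeq a_m\quad&\Longrightarrow\quad\sum_ma_m<\infty .\label{summable}
\end{align}
For \eqref{average}, apply Markov's inequality to $\sum_na_{mn}^2{\bf 1}_{|G_{mn}|<\eta a_{mn}}$. For \eqref{summable}, use $\nu\leq\mu$ to find $\eta\in(0,1)$ and $m_0$ such that $\nu\{\Xi_m\geq\eta a_m\}\geq\nu(U)/2$ for $m\geq m_0$. Proposition~\ref{key}, with $\tau_m=\min(1,a_m)$ for $m_0\leq m\leq m_1$, gives $\eta\,\nu(U)(\Sigma-1)\leq C\sqrt\Sigma$. So $\Sigma$ is bounded independently of $m_1$.

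The next lemma passes from a gradient to the function itself.

\begin{lem}\label{anti}
Let $G_m$ be holomorphic and uniformly bounded on the complex ball $4U$. Let $0<a_m\to0$ and $\beta>0$, and set $I_m=\{l\neq0:\ \sigma_l\leq a_m^\beta\}$. If $\sum_{l\in I_m}\sigma_l^2|\partial_lG_m|^2\succeq a_m^2$, then $G_m\succeq a_m$.
\end{lem}

\begin{proof}
Write $u=u'+u''$, where $u''$ contains the modes in $I_m$, and set $|\nabla G|^2=\sum_{l\in I_m}\sigma_l^2|\partial_lG|^2$. For $1/\eps<r_0<r$,
\[
\int\|u''\|_{\ell^r}^r\,d\mu\leq Ca_m^{\beta(r-r_0)}\sum_l\sigma_l^{r_0}.
\]
So there is $\beta'>0$ such that $\|u''\|_{\ell^r}\leq a_m^{\beta'}$ outside a set of measure $o(1)$. Fix an integer $J\geq2/\beta'$. For $u'\in2U$, let $P$ be the Taylor polynomial of degree $J$ of $u''\mapsto G_m(u'+u'')$ at $0$. For $u\in U$ outside the exceptional set, Cauchy's estimates give
\[
|G_m-P|+|\nabla(G_m-P)|\leq Ca_m^2 .
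\]
Conditionally on $u'$, $P$ is a polynomial of degree at most $J$ in Gaussian variables. Hence $\E|\nabla P|^2\leq J\,\E|P|^2$. The Carbery-Wright inequality \cite{CW}, which does not depend on the dimension, states that $|P|<\eta(\E|P|^2)^{1/2}$ with probability at most $C_J\eta^{1/J}$. Thus $|P|\geq\eta^2|\nabla P|$ except with probability $C_J\eta^{1/J}+J\eta^2$. Outside these sets, and for large $m$, $|\nabla G_m|\geq\eta a_m$ implies $|G_m|\geq\eta^3a_m/2$.
\end{proof}

We can now prove that $\cD(\sigma)<\infty$. Throughout, $k=m-n\neq0$. Note that $n\geq m/2$ implies $n\geq|k|$. By \eqref{A},
\begin{equation}\label{power}
1/|k|\gtrsim\sigma_j^{1/\eps}\qquad\text{whenever }|j|\geq|k| .
\end{equation}
We use Lemma~\ref{anti} with a fixed $\beta<(2+1/\eps)^{-1}$.

{\bf First step: comparable variances.}
We claim that $R_{mn}\succeq\sqrt{p_k}$ for $n\geq m/2$. Along a subsequence, either $k$ is constant or $|k|\to\infty$. In the first case the claim follows from (R3). In the second, (R2) gives $\sigma_k\partial_kR_{mn}\succeq\sqrt{p_k}$. By \eqref{power}, $\sigma_k\leq(\sqrt{p_k})^\beta$ for large $|k|$, so Lemma~\ref{anti} proves the claim. By \eqref{average} and \eqref{summable},
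\begin{equation}\label{near}
\sum_m\ \sum_{n\geq m/2}p_{m-n}\vartheta_{mn}^2<\infty .
\end{equation}

{\bf Second step: distant variances.}
We claim that
\begin{equation}\label{far}
\sum_m\ \sum_{n\geq m/2,\ \sigma_n^2\geq2\sigma_m^2}p_{m-n}\frac{\sigma_n^2}{\sigma_m^2}<\infty .
\end{equation}
The pairs with $\sigma_k<\sigma_m$ and $n<10|k|$ contribute at most $\sum_n\sigma_n^2\sum_{|k|>n/10}k^{-2}<\infty$. Let ${\mathcal F}_m$ be the set of the remaining $n$. For $n\in{\mathcal F}_m$ we have $\vartheta_{mn}\geq1/3$, and $\vartheta_{mk}k/n\geq-1/10$ if $k>0$. By \eqref{near}, $|k|\to\infty$ as $m\to\infty$, uniformly for $n\in{\mathcal F}_m$. We compute
\[
\partial_k\partial_nF_m=\vartheta_{mn}\partial_kR_{mn}+{\bf 1}_{k>0}\vartheta_{mk}\partial_nR_{mk}+\sum_{l\geq1}\vartheta_{ml}(\partial_k\partial_nR_{ml})u_l .
\]
By (R2), at each point of $U$,
\[
|k|\,\partial_k\partial_nF_m=c_\pm\big(\vartheta_{mn}+{\bf 1}_{k>0}\vartheta_{mk}k/n\big)+o(1).
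\]
Hence $\partial_k\partial_nF_m\succeq1/|k|$.

Write $\{k,n\}=\{j,j'\}$ with $\sigma_j\leq\sigma_{j'}$. By (R1) and Cauchy's estimate, $F_m$ and $\partial_jF_m$ are uniformly bounded on the complex ball $4U$. By \eqref{power}, $\sigma_{j'}\leq(\sigma_{j'}/|k|)^\beta$ for large $m$. So Lemma~\ref{anti} gives $\partial_jF_m\succeq\sigma_{j'}/|k|$. By \eqref{average},
\[
\sum_{n\in{\mathcal F}_m}\sigma_j^2|\partial_jF_m|^2\succeq a_m^2,\qquad\text{where }a_m^2=\sum_{n\in{\mathcal F}_m}p_k\sigma_n^2\longrightarrow0 .
\]
Distinct $n$ give distinct $j$. By \eqref{power}, $a_m\geq\sigma_j\sigma_{j'}/|k|\gtrsim\sigma_j^{2+1/\eps}$, so all these $j$ belong to $I_m$ for large $m$. A second use of Lemma~\ref{anti}, along the $m$ with $a_m>0$, gives $F_m\succeq a_m$. Thus $\Xi_m\succeq a_m^2/\sigma_m^2$, and \eqref{summable} proves \eqref{far}.

{\bf Third step: conclusion.}
The summand of \eqref{D} is symmetric in $m$ and $n$, so we may sum instead over all pairs with $\sigma_n>\sigma_m$.

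If $\sigma_n^2<2\sigma_m^2$, the summand is at most $5p_k\vartheta_{mn}^2$. The pairs with $n\geq m/2$ are controlled by \eqref{near}. The others have $n<k$, and contribute at most $5\sum_{k\geq1}kp_k<\infty$.

If $\sigma_n^2\geq2\sigma_m^2$, the summand is at most $p_k\sigma_n^2/\sigma_m^2$. The pairs with $n\geq m/2$ are controlled by \eqref{far}. Suppose then that $n<k$. If $\sigma_k^2<2\sigma_m^2$, the summand is at most $2\sigma_n^2/k^2$, which is summable over $k>n$. Otherwise it is at most $p_n\sigma_k^2/\sigma_m^2$, which is the term of \eqref{far} associated with the pair $(m,k)$.

Hence $\cD(\sigma)<\infty$, and Theorem~\ref{main} is proved. \qed

\section{Proof of the corollaries}\label{s6}
\begin{proof}[Proof of Corollary~\ref{ex}]
The three sequences satisfy \eqref{A} and $\sigma_m\leq C\sigma_n$ for $m\geq n$, hence also \eqref{H}. For $n<k$,
\[
p_k\,w(n,n+k)^2\leq C\frac{\sigma_n^2\sigma_k^2}{k^2\sigma_{n+k}^2}\leq C\frac{\sigma_n^2}{k^2}+Cp_n\,w(k,k+n)^2 .
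\]
So it suffices to sum $p_kw(n,n+k)^2$ over $k\leq n$. In this range $w(n,n+k)$ is at most $Ck/n$ in case (a), $Ckn^{\gamma-1}e^{a\gamma k^\gamma}$ in case (b) with $\gamma<1$, and $Ckn^{\gamma-1}$ in case (c). The sum therefore converges in (a), and in (b) and (c) when $\gamma<1/2$.

For $\gamma\geq1/2$ we already have $\psi(1)=\infty$. Indeed $w(n,n+1)\gtrsim n^{\gamma-1}$ for all $n$ in case (b). In case (c) the same holds for all large $n$ with $|\cos n^\gamma|\geq1/2$, and these $n$ have positive density.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dyn}]
The first assertion holds because $\mu$ is equivalent to the invariant measure $\rho_\sigma$. The last one is the Poincar\'e recurrence theorem for $\rho_\sigma$ and $\Phi_1$, applied to a countable basis of open sets of $E$.

If $G$ is a function of the $\gamma_n$, then $G\rho_\sigma$ is invariant. Conversely, a finite invariant measure $G\rho_\sigma$ is invariant under all the $S_\theta$ by Lemma~\ref{weyl}, and so is $\rho_\sigma$. Hence $G=\int G\circ S_\theta\,d\theta$ almost everywhere, and the right side depends only on the $\gamma_n$.
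\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} P. Borwein, T. Erd\'elyi, {\it Polynomials and polynomial inequalities}, Graduate Texts in Mathematics 161, Springer, 1995.
\bibitem{CW} A. Carbery, J. Wright, {\it Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$}, Math. Res. Lett. 8 (2001), 233--248.
\bibitem{CC} F. Cipriano, A. B. Cruzeiro, {\it Flows associated to tangent processes on the Wiener space}, J. Funct. Anal. 166 (1999), 310--331.
\bibitem{CT} J. Coe, L. Tolomeo, {\it Sharp quasi-invariance threshold for the cubic Szeg\H o equation}, arXiv:2404.14950.
\bibitem{Cr} A. B. Cruzeiro, {\it \'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron-Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983), 206--227.
\bibitem{Deng} Y. Deng, {\it Invariance of the Gibbs measure for the Benjamin-Ono equation}, J. Eur. Math. Soc. 17 (2015), 1107--1198.
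\bibitem{DTV} Y. Deng, N. Tzvetkov, N. Visciglia, {\it Invariant measures and long time behaviour for the Benjamin-Ono equation III}, Comm. Math. Phys. 339 (2015), 815--857.
\bibitem{GK} P. G\'erard, T. Kappeler, {\it On the integrability of the Benjamin-Ono equation on the torus}, Comm. Pure Appl. Math. 74 (2021), 1685--1747.
\bibitem{GKT} P. G\'erard, T. Kappeler, P. Topalov, {\it Sharp well-posedness results of the Benjamin-Ono equation in $H^s({\mathbb T},\R)$ and qualitative properties of its solutions}, Acta Math. 231 (2023), 31--139.
\bibitem{Liu} Z. Liu, {\it On the classification of invariant Gaussian measures for the 2D Euler equation}, arXiv:2608.01019.
\bibitem{Na} A. Nakamura, {\it B\"acklund transform and conservation laws of the Benjamin-Ono equation}, J. Phys. Soc. Japan 47 (1979), 1335--1340.
\bibitem{Nu} D. Nualart, {\it The Malliavin calculus and related topics}, second edition, Springer, 2006.
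\bibitem{Pi} G. Pisier, {\it Riesz transforms: a simpler analytic proof of P. A. Meyer's inequality}, S\'eminaire de Probabilit\'es XXII, Lecture Notes in Math. 1321, Springer, 1988, 485--501.
\bibitem{Sy} M. Sy, {\it Invariant measure and long time behavior of regular solutions of the Benjamin-Ono equation}, Anal. PDE 11 (2018), 1841--1879.
\bibitem{Tao} T. Tao, {\it Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004), 27--49.
\bibitem{Tz1} N. Tzvetkov, {\it Construction of a Gibbs measure associated to the periodic Benjamin-Ono equation}, Probab. Theory Related Fields 146 (2010), 481--514.
\bibitem{Tz2} N. Tzvetkov, {\it Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015), e28.
\bibitem{Tz3} N. Tzvetkov, {\it New non degenerate invariant measures for the Benjamin-Ono equation}, C. R. Math. 362 (2024), 77--86.
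\bibitem{TV0} N. Tzvetkov, N. Visciglia, {\it Gaussian measures associated to the higher order conservation laws of the Benjamin-Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 249--299.
\bibitem{TV1} N. Tzvetkov, N. Visciglia, {\it Invariant measures and long time behaviour for the Benjamin-Ono equation}, Int. Math. Res. Not. 2014, no. 17, 4679--4714.
\bibitem{TV2} N. Tzvetkov, N. Visciglia, {\it Invariant measures and long time behaviour for the Benjamin-Ono equation II}, J. Math. Pures Appl. 103 (2015), 102--141.
\end{thebibliography}

\end{document}
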